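\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\BMO}{{\rm BMO}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Multidimensional quadratic-linear BSDEs\\ without the Markov property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the BSDE
$$
Y_t=\xi+\int_t^T\{F(s,Y_s,Z_s)+Z_sG(s,Y_s,Z_s)\}\,ds-\int_t^TZ_s\,dW_s
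$$
has a bounded solution for every bounded terminal condition $\xi$ if $F$ is subquadratic
in $z$, $G$ grows at most linearly in $z$, and the driver satisfies a local Lipschitz
condition and a one-sided growth condition. The dimensions of $Y$ and $W$ are arbitrary,
the dependence of the data on the Brownian path is only measurable, and nothing is
assumed to be small. We also show that the closure of the set of solution values is convex
and moves continuously in time. Uniqueness can fail, even for a deterministic driver.
If $F=0$ and $G$ is Lipschitz, it holds for generic $\xi$.
\end{abstract}

\section{Introduction}

The subject of this paper is the BSDE
\begin{equation}\label{bsde}
Y_t=\xi+\int_t^T\{F(s,Y_s,Z_s)+Z_sG(s,Y_s,Z_s)\}\,ds-\int_t^TZ_s\,dW_s
\end{equation}
for a pair $(Y,Z)$ with values in $\R^d\times\R^{d\times n}$. The terminal condition is bounded,
$F$ grows more slowly than $|z|^2$, and $G$ grows at most like $|z|$. Borrowing a term from
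Xing and \v Zitkovi\'c (2018), we call such equations quadratic-linear.

Pardoux and Peng (1990) solved Lipschitz BSDEs in any dimension, and Kobylanski (2000)
solved quadratic ones for $d=1$. Frei and dos Reis (2011) showed that a quadratic system
with bounded terminal condition can be unsolvable. Positive results for $d\ge2$ therefore
need further assumptions. These are typically smallness, as in Tevzadze (2008), Frei (2014)
and Harter and Richou (2019), or a diagonal or triangular structure, as in Hu and Tang (2016),
Jackson and \v Zitkovi\'c (2022) and Fan et al.\ (2023, 2025, 2026).
Equation \eqref{bsde} is in general not of these types. Liang et al.\ (2010) studied its weak
solutions. Cheridito and Nam (2015) obtained solutions adapted to the filtration of $W$ in three
situations: the equation is Markovian and an associated FBSDE is solvable, it can be
projected to a scalar equation, or the driver is subquadratic. Xing and \v Zitkovi\'c (2018)
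extended the Markovian theory considerably. Nam (2019) considered data that are Lipschitz
in the Brownian path, and Jackson (2023) treated Lipschitz $F$ with $G=z^Tb$ for a constant vector $b$.
The closest result is due to Wang (2026). It concerns $d=2$, $n=1$ and the drivers
$z_i(z_1+z_2)-\alpha_iz_i^2/2$, which a change of coordinates brings into the form
\eqref{bsde} with $F=0$ and a particular deterministic $G$ that is linear in $z$. For these systems,
Wang proved that solutions exist for all bounded $\xi$, that they can be non-unique, and that they are
generically unique.

We prove existence for \eqref{bsde} in all dimensions $d$ and $n$, with random coefficients,
nonlinear $G$ and an arbitrary bounded $\xi$. So for locally Lipschitz drivers in the sense of (A4) below,
the Markov property, the FBSDE hypothesis, projectability and subquadratic growth of the whole driver
can all be dropped from the existence theorems of Cheridito and Nam (2015).
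We know of no earlier result that covers all bounded $\xi$ even for $d=2$, $n=1$ and the driver $|z|z$.

Section \ref{sec:main} contains the main theorem. Its proof does not pass to the limit in a sequence of
truncated equations, for which no compactness is available. Instead we collect the limiting values of
such equations in a convex set $K_t$ and show that $K$ is continuous in $t$. From every point of $K$ one can
run the equation forward, with an arbitrarily small error, while staying close to $K$. We do this
repeatedly, with errors that decrease faster than the equation can amplify them, and then remove all errors with
one contraction. Sets of values of approximate solutions were used for games by Feinstein et al.\ (2022).
Wang (2026) also works with convex sets of this kind and with a concatenation that terminates almost
surely, although the pieces there are exact solutions. The final step combines the BMO contraction of
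Tevzadze (2008) with the idea of shadowing from dynamical systems; see Pilyugin (1999).
In Section \ref{sec:diag} we add a diagonal quadratic term to the driver and obtain Wang's existence theorem
in all dimensions. Section \ref{sec:unique} shows that uniqueness cannot be added to the
main theorem, but is generic if $F=0$ and $G$ is Lipschitz.\\[2mm]
{\bf Notation:}\\
Fix $T>0$. All objects below are functionals of $W$. So we take $\Omega=C([0,T],\R^n)$ with the Wiener
measure $\bbP$, the coordinate process $W$ and the augmented filtration $(\cF_t)$.
Stopping times have values in $[0,T]$, and $\E_\tau$ is the conditional expectation given $\cF_\tau$.
Vectors are columns, $|\cdot|$ is the Euclidean norm of a vector or matrix, and $\|\cdot\|_p$ is the $L^p$-norm.
The coefficients $F$ and $G$ take values in $\R^d$ and $\R^n$. They are jointly measurable,
predictable in $(t,\omega)$, and $\omega$ is usually omitted. We use the spaces
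\begin{itemize}
\item $\bbS^p$: continuous adapted $Y$ with $\|Y\|_{\bbS^p}:=\|\sup_t|Y_t|\|_p<\infty$
\item $\bbH^2$: predictable $Z$ with $\|Z\|^2_{\bbH^2}:=\E\int_0^T|Z_t|^2dt<\infty$
\item $\bbH^\BMO$: predictable $Z$ with $\|Z\|_\BMO^2:=\sup_\tau\|\E_\tau\int_\tau^T|Z_t|^2dt\|_\infty<\infty$.
\end{itemize}
The same norms are used on stochastic intervals. A \emph{bounded solution} is a solution with
$Y\in\bbS^\infty$ and a predictable $Z$ such that $\int_0^T|Z_t|^2dt<\infty$ a.s.

We need the following facts from Kazamaki (1994). If $H\in\bbH^\BMO$ is $\R^n$-valued, the stochastic
exponential of $\int H^TdW$ defines a probability measure $\bbQ^H\sim\bbP$, under which $W-\int H\,dt$ is a
Brownian motion. By the reverse H\"older and energy inequalities, there are $c$ and $q\in(1,\infty)$,
depending only on an upper bound for $\|H\|_\BMO$, such that
\begin{equation}\label{rh}
\E^{\bbQ^H}_\tau|\eta|\le c\,(\E_\tau|\eta|^q)^{1/q},\qquad
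\E^{\bbQ^H}_\tau\int_\tau^T|Z_t|^2dt\le c\,\|Z\|^2_\BMO
\end{equation}
for all stopping times $\tau$, random variables $\eta$ and $Z\in\bbH^\BMO$.

\section{Quadratic-linear BSDEs}\label{sec:main}

Write $f(t,y,z):=F(t,y,z)+zG(t,y,z)$. Let $C\in\R_+$, and let $\rho,\psi:\R_+\to\R_+$ be nondecreasing with
$\psi(r)/r^2\to0$ as $r\to\infty$. We impose the following conditions, for all values of the arguments:
\begin{itemize}
\item[(A1)] $\xi$ is $\cF_T$-measurable and $|\xi|\le C$
\item[(A2)] $y^Tf(t,y,z)\le C(1+|y|^2)+\frac14|z|^2+\rho(|y|)\,|y^Tz|\,(1+|z|)$
\item[(A3)] $|F(t,y,z)|\le\rho(|y|)\psi(|z|)$ and $|G(t,y,z)|\le\rho(|y|)(1+|z|)$
\item[(A4)] $|f(t,y,z)-f(t,y',z')|$\\
\hspace*{5mm}$\le\rho(|y|\vee|y'|)\{(1+|z|^2+|z'|^2)|y-y'|+(1+|z|+|z'|)|z-z'|\}$.
\end{itemize}

\begin{theorem}\label{main}
Under {\rm (A1)--(A4)}, the BSDE \eqref{bsde} has a solution $(Y,Z)\in\bbS^\infty\times\bbH^\BMO$.
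Every bounded solution belongs to this space and satisfies
\begin{equation}\label{bound}
1+|Y_t|^2\le(1+C^2)e^{2C(T-t)}.
\end{equation}
Moreover, there is an adapted process $K$ of nonempty compact convex subsets of $\R^d$, with paths that are
continuous in the Hausdorff distance, such that the following hold:
\begin{itemize}
\item[{\rm (i)}] Every bounded solution a.s.\ satisfies $Y_t\in K_t$ for all $t$.
\item[{\rm (ii)}] For every stopping time $\tau$, every $\cF_\tau$-measurable $\eta\in K_\tau$ and every
$\delta>0$, there is a bounded solution with $|Y_\tau-\eta|\le\delta$ a.s.
\end{itemize}
\end{theorem}

\begin{remark}
Given (A3), condition (A2) holds, with a larger $C$, if $y^TF\le C|y|(1+|y|+|z|)$. In particular, (A2)--(A4) hold if $F$
and $G$ are uniformly Lipschitz in $(y,z)$ and bounded at $(y,z)=(0,0)$. So the theorem contains the existence
part of Proposition 2.3 of Cheridito and Nam (2015). Their conditions (B1)--(B4) imply (A1)--(A4) with $F=f$ and $G=0$,
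so it also contains the existence part of their Theorem 4.1. Their Theorems 2.1 and 3.2 give existence without a
Lipschitz condition, and we recover existence in those settings only for drivers that satisfy (A3) and (A4).
For $d=1$, every driver with $|f|\le\rho(|y|)(1+|z|^2)$ satisfies (A3), with $F=f/(1+|z|^2)$ and $G=z^TF$.
\end{remark}

We assume (A1)--(A4) in the rest of this section. The proof uses the relaxed equation
\begin{equation}\label{relax}
dY_t=-\theta_tf(t,Y_t,Z_t)\,dt+Z_t\,dW_t,
\end{equation}
in which $\theta$ is a predictable process with values in $[0,1]$. We begin with standard a priori estimates.

\begin{lemma}\label{apriori}
Let $(Y,Z)$ satisfy \eqref{relax} on a stochastic interval $[\tau,\sigma]$, with $|Y|\le r$ and
$\int_\tau^\sigma|Z_t|^2dt<\infty$ a.s. Then $\|Z1_{(\tau,\sigma]}\|_\BMO\le B(r)$ for a constant $B(r)$ that
depends only on $r$, $C$, $\rho$ and $T$. If the interval is $[0,T]$ and $Y_T=\xi$, then \eqref{bound} holds.
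\end{lemma}

\begin{proof}
Put $\lambda=1+4\rho(r)^2$ and $c_r=2C(1+r^2)+1/4$. By (A2) and Young's inequality,
$2\theta Y^Tf\le c_r+\frac34|Z|^2+2\lambda|Y^TZ|^2$. So the drift of $e^{\lambda|Y|^2}$ is
$$
\lambda e^{\lambda|Y|^2}\big(|Z|^2-2\theta Y^Tf+2\lambda|Y^TZ|^2\big)\ge\tfrac14|Z|^2-\lambda c_re^{\lambda r^2}.
$$
Localization and conditional expectation give the first claim, with $B(r)^2=4e^{\lambda r^2}(1+\lambda c_rT)$.
For the second claim we use the change of measure of Cheridito and Nam (2015, Lemma 4.3). Let
$H=\rho(|Y|)(1+|Z|)Z^TY/|Z^TY|$, with $0/0=0$. Then $H\in\bbH^\BMO$. By (A2), the drift of
$e^{2Ct}(1+|Y_t|^2)$ under $\bbQ^H$ is at least $e^{2Ct}|Z_t|^2/2$. This process is bounded, so it is a
$\bbQ^H$-submartingale, and \eqref{bound} follows.
\end{proof}

Set $R=(1+C^2)^{1/2}e^{CT}$ and $B=B(R)$. Fix $L\ge\rho(R+2)\vee1$ so large that $|f(t,y,z)|\le L(1+|z|^2)$ for
$|y|\le R+2$. For every $\eps>0$ there is a constant $c_\eps$ such that
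\begin{equation}\label{psi}
L\psi(r)\le\eps r^2+c_\eps\quad\text{for all }r\ge0.
\end{equation}
For $m\in\mathbb N$, let $\cA_m$ be the set of all $Y\in\bbS^\infty$ with $Y_T=\xi$ that satisfy \eqref{relax} on $[0,T]$
for some $Z$ and $\theta$ such that
$$
\theta_t=1\quad\text{whenever}\quad|Z_t|\le m.
$$
The sets $\cA_m$ decrease in $m$, and each contains all bounded solutions of \eqref{bsde}. By Lemma \ref{apriori},
their elements satisfy $|Y|\le R$ and $\|Z\|_\BMO\le B$.

Let $\chi(r)=1\wedge(1-r)^+$. The driver
$$
f_m(t,y,z):=\chi(|y|-R)\,\chi(|z|-m)\,f(t,y,z)
$$
is bounded and uniformly Lipschitz. By Pardoux and Peng (1990), the BSDE with data $(\xi,f_m)$ has a solution,
which is bounded. By Lemma \ref{apriori} it is bounded by $R$. So the first cut-off is inactive, and the solution
lies in $\cA_m$. More generally, take $Y^1,Y^2,\ldots\in\cA_m$, a stopping time $\sigma$ and an
$\cF_\sigma$-measurable index $J$. Define a process that equals $Y^J$ on $[\sigma,T]$ and, on $[0,\sigma]$, solves the BSDE with
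driver $f_m$ and terminal value $Y^J_\sigma$. The same argument shows that it lies in $\cA_m$. We call it the
\emph{backward extension of $Y^J$ from $\sigma$}.

Choose a sequence $(Y^{m,j})_{j\ge1}$ in $\cA_m$ that is dense in $\cA_m$ for the $\bbS^2$-norm, and define
$$
K^m_t:=\overline{\rm conv}\{Y^{m,j}_t:j\ge1\},\qquad K_t:=\bigcap_mK^m_t.
$$
Convergence in $\bbS^2$ implies a.s.\ uniform convergence of a subsequence. So each $Y\in\cA_m$ a.s.\ satisfies
$Y_t\in K^m_t$ for all $t$. In particular, outside one null set, $K^{m+1}_t\subset K^m_t$ for all $m$ and $t$.
Hence $K_t$ is nonempty, compact, convex and contained in the ball of radius $R$. Also $K_T=\{\xi\}$, and statement (i) of
Theorem \ref{main} holds. The continuity of $K$ will come from the next lemma.

\begin{lemma}\label{cont}
Let $X$ be a bounded real predictable process, $c\in\R_+$ and $q\in[1,\infty)$. Let $w:\R_+\to\R_+$ be nondecreasing with
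$w(0+)=0$. Suppose that
\begin{equation}\label{star}
\|(X_\tau-a)^\pm\|_q\le c\,\|(X_\sigma-a)^\pm\|_q+w(\|\sigma-\tau\|_q)
\end{equation}
for both signs, all stopping times $\tau\le\sigma$ and all bounded $\cF_\tau$-measurable $a$.
Then almost all paths of $X$ are continuous.
\end{lemma}

\begin{proof}
A bounded optional process is right-continuous if $\E X_{\tau_k}\to\E X_\tau$ for all stopping times
$\tau_k\downarrow\tau$. A bounded predictable process is left-continuous if the same holds for all predictable times
$\tau_k\uparrow\tau$. These are Theorems VI.48 and VI.49 of Dellacherie and Meyer (1982).

Let $\tau_k\uparrow\tau$ and $a_k=\E_{\tau_k}X_\tau$. Brownian martingales are continuous, so $a_k\to X_\tau$ in $L^q$.
By \eqref{star}, $\|X_{\tau_k}-a_k\|_q\to0$. Hence $X_{\tau_k}\to X_\tau$ in $L^q$.

Now let $\tau_k\downarrow\tau$. The variables $l=\liminf X_{\tau_k}$ and $l'=\limsup X_{\tau_k}$ are
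$\cF_\tau$-measurable. Fix $\eps>0$. For $j<k$, let $\sigma_{jk}$ be the minimum of $\tau_j$ and those $\tau_i$,
$j\le i\le k$, for which $X_{\tau_i}\le l+\eps$. This is a stopping time between $\tau_k$ and $\tau_j$, and
$\bbP(X_{\sigma_{jk}}>l+\eps)\to0$ as $k\to\infty$. Applying \eqref{star} to $\tau_k\le\sigma_{jk}$ gives
$$
\limsup_k\|(X_{\tau_k}-l-\eps)^+\|_q\le w(\|\tau_j-\tau\|_q).
$$
Since $j$ and $\eps$ are arbitrary, $(X_{\tau_k}-l)^+\to0$ in $L^q$. By symmetry, $(l'-X_{\tau_k})^+\to0$ in $L^q$.
So $l'=l$, and $X_{\tau_k}\to l$ a.s. Finally, \eqref{star} with $\sigma=\tau_k$ and $a=l$ shows that $X_\tau=l$.
\end{proof}

\begin{lemma}\label{tube}
{\rm (a)} Almost surely, $K$ is continuous and $K^m_t\to K_t$ uniformly in $t$, both for the Hausdorff distance.

{\rm (b)} If $\tau$ is a stopping time and $\eta\in K_\tau$ is $\cF_\tau$-measurable, then
$\inf_{Y\in\cA_m}\E|Y_\tau-\eta|=0$ for every $m$.
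\end{lemma}

\begin{proof}
(a) For a unit vector $p$, let $h^m_t(p)=\sup_jp^TY^{m,j}_t$ and $h_t(p)=\lim_mh^m_t(p)$. These are the support functions of
$K^m_t$ and $K_t$, and they are bounded predictable processes. We verify \eqref{star} for them.

Let $Y\in\cA_m$ and $H=\theta G(\cdot,Y,Z)$. Then $\|H\|_\BMO\le L(\sqrt T+B)$, so the constants in \eqref{rh} can be chosen
independently of $m$ and $Y$. For $\tau\le\sigma$,
$$
Y_\tau=\E^{\bbQ^H}_\tau\Big[Y_\sigma+\int_\tau^\sigma\theta_tF(t,Y_t,Z_t)\,dt\Big].
$$
So \eqref{rh} and \eqref{psi} give, for bounded $\cF_\tau$-measurable $a$ and every $\eps>0$,
\begin{equation}\label{onesided}
(p^TY_\tau-a)^\pm\le c\,\Big(\E_\tau\big[\{(p^TY_\sigma-a)^\pm\}^q\big]\Big)^{1/q}
+\eps cB^2+cc_\eps\big(\E_\tau(\sigma-\tau)^q\big)^{1/q}.
\end{equation}
Put $w(r)=\inf_\eps(\eps cB^2+cc_\eps r)$. For the plus sign, apply \eqref{onesided} to $Y^{m,j}$, bound
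$p^TY^{m,j}_\sigma$ by $h^m_\sigma(p)$, and take first the supremum over $j$ and then $L^q$-norms. This gives \eqref{star} for
$h^m(p)$. For the minus sign, fix $\delta>0$ and let $J$ be the first index with $p^TY^{m,J}_\sigma\ge h^m_\sigma(p)-\delta$.
The backward extension $Y$ of $Y^{m,J}$ from $\sigma$ satisfies
$$
(h^m_\tau(p)-a)^-\le(p^TY_\tau-a)^-,\qquad(p^TY_\sigma-a)^-\le(h^m_\sigma(p)-a)^-+\delta.
$$
Apply \eqref{onesided} to $Y$ and let $\delta\to0$. This proves \eqref{star} for $h^m(p)$. By bounded convergence, it also holds for $h(p)$.

By Lemma \ref{cont}, a.s.\ all $h^m(p)$ and $h(p)$ are continuous in $t$ for $p$ in a countable dense subset of the sphere.
They are $R$-Lipschitz in $p$ and therefore jointly continuous. Dini's theorem shows that $h^m\downarrow h$
uniformly in $(t,p)$. This proves (a), because the Hausdorff distance of compact convex sets is the uniform distance of their support
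functions.

(b) We have $\eta\in K^m_\tau$. Enumerate the rational convex combinations of the $Y^{m,j}_\tau$, select the first one within a given
distance of $\eta$, and truncate the selection. This shows that $\eta$ is an $L^1$-limit of variables
$\eta'=\sum_{j\le k}\beta_jY^{m,j}_\tau$ with deterministic $k$ and $\cF_\tau$-measurable convex weights $\beta_j$.
It suffices to approximate such an $\eta'$.

Let $s>0$ and $\sigma=(\tau+s)\wedge T$. On $\{\tau+s\le T\}$, the increment $W_\sigma-W_\tau$ has a nondegenerate Gaussian
law given $\cF_\tau$. So there is an $\cF_\sigma$-measurable index $J\le k$ with $\bbP(J=j\mid\cF_\tau)=\beta_j$ on this event.
Set $J=1$ elsewhere. Then $\E_\tau Y^{m,J}_\tau=\eta'$ on $\{\tau+s\le T\}$ and on $\{\tau=T\}$. The backward extension $Y$ of
$Y^{m,J}$ from $\sigma$ satisfies $Y_\tau=\E_\tau[Y^{m,J}_\sigma+\int_\tau^\sigma f_m(t,Y_t,Z_t)dt]$. Hence
$$
\E|Y_\tau-\eta'|\le\sum_{j\le k}\E|Y^{m,j}_\sigma-Y^{m,j}_\tau|+s\sup|f_m|+2R\,\bbP(T-s<\tau<T),
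$$
which tends to zero with $s$.
\end{proof}

An element of $\cA_m$ need not be an approximate solution of \eqref{bsde}. The set $\{|Z|>m\}$ has small measure, but it may
carry a large part of the quadratic variation. On this set, however, the quadratic part of the drift error lies in the range of $Z$.
The next lemma uses this to absorb the error in a small shift of the Brownian path.

\begin{lemma}\label{approx}
Let $\tau$ be a stopping time, $\eta\in K_\tau$ an $\cF_\tau$-measurable random vector and $\kappa,\eps\in(0,1]$.
There exist a stopping time $\sigma\ge\tau$ and predictable processes $\bar Z$ and $e$ such that
\begin{equation}\label{forward}
\bar Y_t=\eta-\int_\tau^t\{f(s,\bar Y_s,\bar Z_s)+e_s\}\,ds+\int_\tau^t\bar Z_s\,dW_s,\qquad\tau\le t\le\sigma,
\end{equation}
holds for a continuous adapted process $\bar Y$, and
\begin{gather}
\int_\tau^\sigma(1+|\bar Z_t|^2)\,dt\le\kappa,\qquad\int_\tau^\sigma|e_t|\,dt\le\eps,\qquad
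\sup_{\tau\le t\le\sigma}\dist(\bar Y_t,K_t)\le\eps\quad\text{a.s.},\label{small}\\
\bbP\Big(\sigma<T,\ \int_\tau^\sigma(1+|\bar Z_t|^2)\,dt<\kappa\Big)\le\eps.\label{progress}
\end{gather}
\end{lemma}

\begin{proof}
We carry out a construction for each $m\ge2$ and choose $m$ at the end. Unless stated otherwise, limits are taken as $m\to\infty$.
The index $m$ is mostly suppressed.

\emph{Step 1: Discretization.}
By Lemma \ref{tube}(b) there is a $Y^m\in\cA_m$ with $\E|Y^m_\tau-\eta|\le1/m$. Let $Z^m$ and $\theta^m$ belong to it, and put
$$
Z^*=1_{(\tau,T]}Z^m,\quad\gamma^*=1_{(\tau,T]}\theta^mG(\cdot,Y^m,Z^m),\quad\alpha^*=1_{(\tau,T]}\theta^mf(\cdot,Y^m,Z^m).
$$
A \emph{step process} is a bounded process that is constant on each interval $(t_i,t_{i+1}]$ of a finite deterministic
partition of $[0,T]$, its value there being a Borel function of the path up to time $t_i$.
We choose step processes $u,\zeta,\gamma,\alpha$ on a common partition such that $|u|\le R$, $|\gamma|\le L(1+|\zeta|)$,
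the processes $\zeta$ and $\alpha$ vanish on $(t_i,t_{i+1}]$ a.s.\ on $\{t_i<\tau\}$, and
\begin{gather}
\E\sup_t|u_t-Y^m_t|+\|\zeta-Z^*\|_{\bbH^2}+\E\int_0^T\big(|\alpha-\alpha^*|+|\zeta\gamma-Z^*\gamma^*|\big)\,dt\le\frac1m,\label{d1}\\
\E\int_\tau^T1_{\{|\zeta|\le m-1\}}|\alpha-f(t,u,\zeta)|\,dt\le\frac1m.\label{d2}
\end{gather}
To see that this is possible, keep $m$ fixed. Approximate $Z^*$ and $\gamma^*$ in $\bbH^2$, and $\alpha^*$ in $L^1$, by step processes.
Refine the partition, multiply them by $1_{\{\tau\le t_i\}}$ on $(t_i,t_{i+1}]$, and take $u=Y^m_{t_i}$ there. Then project $\gamma$ onto the ball
of radius $L(1+|\zeta|)$. This preserves the convergence, because $|\gamma^*|\le L(1+|Z^*|)$.
Along these approximations the integrand in \eqref{d2} is uniformly integrable and tends to zero in measure. Indeed, on $\{|Z^m|>m\}$ the
indicator tends to zero in measure, and on $\{|Z^m|\le m\}$ we have $\theta^m=1$ and can use the continuity of $f$.

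The process $S_t=\int_0^t\zeta\,dW-\int_0^t\alpha\,ds$ is given by a finite sum and is thus defined for every path.
By \eqref{d1}, $\sup_{t\ge\tau}|\eta+S_t-Y^m_t|\to0$ in probability. Since $Y^m_t\in K^m_t$, Lemma \ref{tube}(a) gives
\begin{equation}\label{d3}
\sup_{t\ge\tau}\big\{|\eta+S_t-u_t|+\dist(\eta+S_t,K_t)\big\}\to0\quad\text{in probability.}
\end{equation}

Next we choose a threshold, as in the biting lemma of Brooks and Chacon (1980). The processes $\zeta$ are bounded in $\bbH^2$, uniformly in $m$.
After passing to a subsequence, $\ell_N=\lim_m\E\int_0^T|\zeta|^21_{\{|\zeta|\le N\}}dt$ exists for all $N\in\mathbb N$.
Choose integers $1\le N_m\le m-1$ that tend to infinity so slowly that $\E\int_0^T|\zeta|^21_{\{|\zeta|\le N_m\}}dt\to\sup_N\ell_N$. Then
\begin{equation}\label{d4}
\lim_{N\to\infty}\limsup_{m\to\infty}\E\int_0^T|\zeta|^21_{\{N<|\zeta|\le N_m\}}\,dt=0.
\end{equation}
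The measure of $\{|\zeta|>N_m\}$ tends to zero, and $|\alpha^*-Z^*\gamma^*|\le L\psi(|Z^*|)$. So \eqref{psi} and \eqref{d1} yield
\begin{equation}\label{d5}
\E\int_0^T1_{\{|\zeta|>N_m\}}|\alpha-\zeta\gamma|\,dt\to0.
\end{equation}

\emph{Step 2: Shifting the path.}
We define a process $\hat W$ and write $\hat\Phi=\Phi\circ\hat W$ for every function $\Phi$ on $\Omega$. Set
$$
\hat W_t=W_t+\int_0^tb_s\,ds,\qquad
b_t=1_{\{|\hat\zeta_t|>N_m,\ \int_0^t|\hat\zeta_s|^2ds\le1\}}\big\{\hat\gamma_t-G(t,\omega,\hat u_t,\hat\zeta_t)\big\}.
$$
Note that $G$ is evaluated at the unshifted path $\omega$. For $t\in(t_i,t_{i+1}]$, the formula for $b_t$ involves $\hat W$ only up to time $t_i$.
So these equations determine an adapted process $\hat W$, one interval after the other.
Where $b\ne0$, we have $|b|\le4L|\hat\zeta|\le4L|\hat\zeta|^2/N_m$. Therefore
$$
\int_0^T|b_t|^2dt\le16L^2,\qquad\sup_t|\hat W_t-W_t|\le4L/N_m.
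$$
By Girsanov's theorem, $\hat W$ is a Brownian motion under $\bbQ^{-b}$, and the second moment of $d\bbP/d\bbQ^{-b}$ under $\bbQ^{-b}$ is at most
$e^{16L^2}$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{ac}
\bbP(\hat W\in A)\le e^{8L^2}\,\bbP(A)^{1/2}
\end{equation}
for all Borel sets $A\subset\Omega$. In particular, composition with $\hat W$ preserves $\cF_T$-measurability and a.s.\ equality.
We use two more consequences:
\begin{itemize}
\item[(S1)] If random variables $\Phi_m$ tend to zero in probability, then so do $\hat\Phi_m$.
\item[(S2)] If $\Phi$ is a fixed measurable map from $\Omega$ to a separable metric space, then $\hat\Phi\to\Phi$ in probability.
\end{itemize}
The first is immediate from \eqref{ac}. For the second, Lusin's theorem provides a compact set $A$, of probability as close to one as we like,
on which $\Phi$ is uniformly continuous. By \eqref{ac}, both $W$ and $\hat W$ lie in $A$ with high probability, and their distance is at most $4L/N_m$.

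Let $\tau'$ be the first partition point that is not smaller than $\tau$. Since $\zeta$ vanishes up to $\tau'$, induction over the partition shows
that $\hat W=W$ on $[0,\tau']$. So $\hat\zeta$ and $\hat S$ vanish up to $\tau'$. For each $i$, the vector $1_{\{\tau\le t_i\}}(1,\tau,\eta)$ is a.s.\ a Borel
function of the path up to $t_i$. Using this on $\{\tau'=t_i\}$, together with \eqref{ac}, we obtain $\hat\tau=\tau$ and $\hat\eta=\eta$ a.s.

\emph{Step 3: The error.}
For $t\ge\tau$ define
$$
\bar Y_t=\eta+\hat S_t,\qquad\bar Z_t=\hat\zeta_t,\qquad e_t=\hat\alpha_t-\bar Z_tb_t-f(t,\bar Y_t,\bar Z_t).
$$
Since $d\hat S=\hat\zeta\,d\hat W-\hat\alpha\,dt$, equation \eqref{forward} holds on $[\tau,T]$. Let
$$
\nu=T\wedge\inf\Big\{t\ge\tau:\int_\tau^t(1+|\bar Z_s|^2)\,ds\ge\kappa\Big\}.
$$
We claim that
\begin{equation}\label{claim}
\sup_{t\ge\tau}\dist(\bar Y_t,K_t)+\int_\tau^\nu|e_t|\,dt\to0\quad\text{in probability.}
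\end{equation}
By \eqref{d3} and (S1), both $\sup_{t\ge\tau}|\bar Y_t-\hat u_t|$ and $\sup_{t\ge\tau}\dist(\bar Y_t,\hat K_t)$ tend to zero in probability.
Apply (S2) to the support function $h$, viewed as a random continuous function of $(t,p)$. It shows that $\hat K_t\to K_t$ uniformly in $t$, in probability.
This settles the first term in \eqref{claim}.

On the event $\{\sup_{t\ge\tau}|\bar Y_t-\hat u_t|\le1\}$, (A4) gives
$$
\int_\tau^\nu|f(t,\bar Y,\bar Z)-f(t,\hat u,\bar Z)|\,dt\le2L\kappa\sup_{t\ge\tau}|\bar Y_t-\hat u_t|.
$$
So we may replace $e$ by $e'=\hat\alpha-\bar Zb-f(\cdot,\hat u,\bar Z)$. On $(\tau,\nu]$ the condition $\int_0^t|\hat\zeta|^2ds\le1$ in the definition of $b$ holds.
Hence, on the part of this interval where $|\bar Z|>N_m$, the terms containing $G$ cancel, and
$$
e'=\hat\alpha-\hat\zeta\hat\gamma-F(\cdot,\hat u,\bar Z).
$$
The integral of $|\hat\alpha-\hat\zeta\hat\gamma|$ over this part tends to zero in probability by \eqref{d5} and (S1). The integral of $|F|$ is at most
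$L\kappa\sup_{r>N_m}\psi(r)/r^2$, which also tends to zero.

Where $|\bar Z|\le N_m$, we have $b=0$ and
$$
e'_t=\big\{\hat\alpha_t-f(t,\hat W,\hat u_t,\hat\zeta_t)\big\}+\big\{f(t,\hat W,\hat u_t,\hat\zeta_t)-f(t,W,\hat u_t,\hat\zeta_t)\big\},
$$
with the path argument of $f$ displayed. The contribution of the first term tends to zero in probability by \eqref{d2} and (S1), since $N_m\le m-1$.
For every fixed $N\in\mathbb N$, the contribution of the second is at most
\begin{equation}\label{two}
\int_0^T\sup_{|y|\le R,\,|z|\le N}|f(t,\hat W,y,z)-f(t,W,y,z)|\,dt+4L\int_0^T|\hat\zeta|^21_{\{N<|\hat\zeta|\le N_m\}}\,dt.
\end{equation}
The first integral tends to zero in probability. This is (S2) for the map $\omega\mapsto f(\cdot,\omega,\cdot,\cdot)$ into the separable Banach space
$L^1([0,T],C(D,\R^d))$, where $D=\{|y|\le R,\,|z|\le N\}$. By \eqref{d4}, Markov's inequality and \eqref{ac}, the probability that the second integral in
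\eqref{two} exceeds a given positive number tends to zero if first $m\to\infty$ and then $N\to\infty$. This proves \eqref{claim}.

\emph{Step 4: Stopping.}
Let $\sigma$ be the minimum of $\nu$ and the first time $t\ge\tau$ at which $\dist(\bar Y_t,K_t)$ or $\int_\tau^t|e_s|ds$ reaches $\eps$.
Both processes start at zero, and they are continuous because $K$ is. So \eqref{small} holds. The event in \eqref{progress} is $\{\sigma<\nu\}$.
By \eqref{claim}, its probability is at most $\eps$ for large $m$.
\end{proof}

\medskip\noindent
{\bf Proof of Theorem \ref{main}}\\
By Lemmas \ref{apriori} and \ref{tube}, only existence and (ii) remain to be shown. Let $\tau$, $\eta$ and $\delta$ be as in (ii).
Fix $\kappa\in(0,1]$ with $14L\sqrt\kappa\le1/4$. We may assume $\delta\le\sqrt\kappa$. Put
$$
\eps_j=\frac{\delta}{16}\,8^{-j},\qquad\tau_0=\tau,\qquad\eta_0=\eta.
$$
For $j=1,2,\ldots$, apply Lemma \ref{approx} to $\tau_{j-1}$, $\eta_{j-1}$, $\kappa$ and $\eps_j$. This gives a stopping time $\tau_j$ and processes
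$\bar Y^j,\bar Z^j,e^j$ on $[\tau_{j-1},\tau_j]$. Let $\eta_j$ be the point of $K_{\tau_j}$ nearest to $\bar Y^j_{\tau_j}$. It is
$\cF_{\tau_j}$-measurable, and $|\eta_j-\bar Y^j_{\tau_j}|\le\eps_j$. Also $|\bar Y^j|\le R+1$.

We now correct all pieces at once. Consider sequences $x=(U^j,V^j)_{j\ge1}$, where $(U^j,V^j)\in\bbS^\infty\times\bbH^\BMO$ on $[\tau_{j-1},\tau_j]$. Put
$$
\|x\|_j=\|U^j\|_{\bbS^\infty}\vee\|V^j\|_\BMO,\qquad\|x\|=\sup_j8^j\|x\|_j.
$$
The ball $\mathcal B=\{\|x\|\le\delta\}$ is complete. For $x\in\mathcal B$, let
$$
g^j(x)=f(\cdot,\bar Y^j+U^j,\bar Z^j+V^j)-f(\cdot,\bar Y^j,\bar Z^j)-e^j.
$$
Define $\phi(x)=(\tilde U^j,\tilde V^j)_{j\ge1}$ by martingale representation through
$$
\tilde U^j_t=U^{j+1}_{\tau_j}+\eta_j-\bar Y^j_{\tau_j}+\int_t^{\tau_j}g^j_s(x)\,ds-\int_t^{\tau_j}\tilde V^j_s\,dW_s,\qquad\tau_{j-1}\le t\le\tau_j.
$$
For a process $g$ on the $j$-th interval, write $\|g\|_*=\sup_\nu\|\E_\nu\int_\nu^{\tau_j}|g_s|ds\|_\infty$, where $\nu$ runs through the stopping times in that interval.
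If $(U,V)$ solves such an equation with terminal value $a$ and source $g$, conditional expectation and It\^o's formula give
$$
\|U\|_{\bbS^\infty}\le\|a\|_\infty+\|g\|_*,\qquad\|V\|^2_\BMO\le\|a\|^2_\infty+2\|U\|_{\bbS^\infty}\|g\|_*.
$$
So both norms are at most $2(\|a\|_\infty+\|g\|_*)$.

For $x\in\mathcal B$ we have $|\bar Y^j+U^j|\le R+2$ and $\|\bar Z^j+V^j\|_\BMO\le2\sqrt\kappa$. Moreover, $\tau_j-\tau_{j-1}\le\kappa$.
By (A4) and the conditional Cauchy--Schwarz inequality, all $x,x'\in\mathcal B$ satisfy
$$
\|g^j(x)-g^j(x')\|_*\le L(9\kappa+5\sqrt\kappa)\|x-x'\|_j\le\tfrac14\|x-x'\|_j.
$$
It follows that
$$
\|\phi(x)-\phi(x')\|_j\le2\|x-x'\|_{j+1}+\tfrac12\|x-x'\|_j,\qquad\|\phi(0)\|_j\le4\eps_j.
$$
Thus $\|\phi(x)-\phi(x')\|\le\frac34\|x-x'\|$ and $\|\phi(0)\|\le\delta/4$. So $\phi$ maps $\mathcal B$ into itself and has a fixed point $(U^j,V^j)_{j\ge1}$.
Set
$$
(Y,Z)=(\bar Y^j+U^j,\ \bar Z^j+V^j)\quad\text{between }\tau_{j-1}\text{ and }\tau_j.
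$$
At $\tau_j$, the two definitions of $Y$ agree, since both give $\eta_j+U^{j+1}_{\tau_j}$. The terms $e^j$ cancel. Hence
$dY=-f(t,Y,Z)dt+Z\,dW$ and $|Y|\le R+2$ on $[\tau,\tau_j]$ for every $j$. Also $|Y_\tau-\eta|=|U^1_\tau|\le\delta$.

It remains to show that the construction reaches $T$. By Lemma \ref{apriori}, $\E\int_\tau^{\tau_j}|Z_t|^2dt\le B(R+2)^2$ for all $j$.
Since $\sum_j\|V^j\|^2_\BMO<\infty$, we get
$$
\sum_j\int_{\tau_{j-1}}^{\tau_j}(1+|\bar Z^j_t|^2)\,dt<\infty\quad\text{a.s.}
$$
So only finitely many terms of this series equal $\kappa$. By \eqref{progress} and the Borel--Cantelli lemma, a.s.\ $\tau_j=T$ for all large $j$.
For these $j$, we have $\eta_j\in K_T=\{\xi\}$, and therefore $|Y_T-\xi|=|U^{j+1}_T|\le\delta8^{-j-1}$. Hence $Y_T=\xi$, and $(Y,Z)$ is a bounded solution
of \eqref{bsde} on $[\tau,T]$.

Taking $\tau=0$ and any $\eta\in K_0$ proves existence for all data that satisfy (A1)--(A4). For general $\tau$, apply this existence result to the
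terminal condition $Y_\tau$ and the driver $1_{\{t\le\tau\}}f$. It extends $(Y,Z)$ to $[0,T]$, which proves (ii).
\qed

\begin{remark}\label{dichotomy}
By (i), (ii) and the convexity of $K$, there are only two possibilities. Either $K$ is single-valued and \eqref{bsde} has exactly one bounded solution, or there
are infinitely many. In the first case, Lemma \ref{tube}(a) shows that the solutions of the Lipschitz BSDEs with data $(\xi,f_m)$ converge to it a.s., uniformly in time.
\end{remark}

\section{BSDEs with an additional diagonal term}\label{sec:diag}

From now on $F=0$. For a constant $C$ and a nondecreasing function $\rho$, we assume
\begin{itemize}
\item[(B1)] $|G(t,0,0)|\le C$
\item[(B2)] $|G(t,y,z)-G(t,y',z')|\le\rho(|y|\vee|y'|)\{(1+|z|)|y-y'|+|z-z'|\}$.
\end{itemize}
Then $f=zG$ satisfies (A2)--(A4) with a larger $\rho$. Every bounded solution is a martingale under $\bbQ^H$ for $H=G(\cdot,Y,Z)$.
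It therefore stays in any closed convex set that contains $\xi$ a.s. Let $z^i$ denote the $i$-th row of $z$.

\begin{corollary}\label{games}
Assume {\rm (B1)--(B2)} and let $\alpha_1,\ldots,\alpha_d\in\R$. For every bounded $\cF_T$-measurable $\xi$, the system
\begin{equation}\label{gamebsde}
Y^i_t=\xi^i+\int_t^T\Big\{Z^i_sG(s,Y_s,Z_s)-\frac{\alpha_i}2|Z^i_s|^2\Big\}ds-\int_t^TZ^i_s\,dW_s,\quad i=1,\ldots,d,
\end{equation}
has a solution in $\bbS^\infty\times\bbH^\BMO$.
\end{corollary}

\begin{proof}
We use the same coordinates as Wang (2026). Let $\varphi_i(y)=\int_0^{y_i}e^{-\alpha_is}ds$. Choose $M$ with $|\xi|\le M$, and let $\pi$ be the
projection onto the box $D=\varphi([-M,M]^d)$. The functions $y(u)=\varphi^{-1}(\pi(u))$ and $\Lambda(u)={\rm diag}(e^{\alpha_iy_i(u)})$ are bounded and Lipschitz.
So $\tilde G(t,u,v)=G(t,y(u),\Lambda(u)v)$ satisfies (B1)--(B2). By Theorem \ref{main}, the BSDE with driver $v\tilde G(t,u,v)$ and terminal condition
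$\varphi(\xi)$ has a solution $(U,V)\in\bbS^\infty\times\bbH^\BMO$. The process $U$ stays in $D$, and It\^o's formula shows that
$(Y,Z)=(\varphi^{-1}(U),\Lambda(U)V)$ solves \eqref{gamebsde}.
\end{proof}

\begin{remark}
For $G=(z^1+\cdots+z^d)^T$, $d=2$ and $n=1$, \eqref{gamebsde} is the system of the risk-sensitive two-player game in Wang (2026), and Corollary \ref{games}
reduces to the existence part of Theorem 1.1 of that paper. The corollary allows any number of components, any number of Brownian motions, and any random $G$
satisfying (B1)--(B2).
\end{remark}

\section{Non-uniqueness and generic uniqueness}\label{sec:unique}

In the Lipschitz Markovian case and in the subquadratic case, Cheridito and Nam (2015) also proved uniqueness. That it can fail for quadratic-linear equations follows from
Wang (2026). Here is an elementary example in which $G$ depends only on $z$. Its rotational structure is in the spirit of the propeller of Kendall (1992).

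\begin{proposition}\label{example}
Let $d=2$, $n=1$, $F=0$ and $G(z)=|z_1|\wedge|z_2|$. There is a terminal condition with four values for which \eqref{bsde} has infinitely many solutions in
$\bbS^\infty\times\bbH^\BMO$.
\end{proposition}

\begin{proof}
Identify $\R^2$ with $\mathbb C$. Then $G(iz)=G(z)$ and $G(\lambda z)=\lambda G(z)$ for $\lambda\ge0$. The function
$$
\Pi(a)=\frac1{2a}\log\frac{1+e^{2a}}2,\qquad\Pi(0)=\frac12,
$$
is continuous on $\R_+$ and tends to $1$ at infinity. Choose $r>0$ with $\Pi(8r/25)=3/4$, and put $c=r(2-i)/(i-1)$.
Let $t_k=T(1-2^{-k})$ and $A_k=\{W_{t_{k+1}}>W_{t_k}\}$. Let $N$ be the first $k\ge0$ for which $A_k$ does not occur. It is finite a.s., and we set $\xi=i^Nc$.

For $p\in\{1/2,3/4\}$ define
$$
v=\frac{r(2-i)}{1-ip}=r\,\frac{2+p+i(2p-1)}{1+p^2},\qquad a=G(v).
$$
Then $a=0$ for $p=1/2$, and $a=8r/25$ for $p=3/4$. In both cases
\begin{equation}\label{match}
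\Pi(a)=p,\qquad c+v=i(c+pv).
\end{equation}
On $[t_k,t_{k+1}]$, the martingale $M_t=\bbP(A_k\mid\cF_t)$ is an increasing function of $W_t-W_{t_k}$, so its integrand is nonnegative. Let
$\beta=(2a)^{-1}\log(1+(e^{2a}-1)M)$ if $a>0$, and $\beta=M$ if $a=0$. Then $0\le\beta\le1$, $\beta_{t_k}=p$, $\beta_{t_{k+1}}=1_{A_k}$, and
$d\beta=\lambda\,dW-a\lambda^2dt$ for a process $\lambda\ge0$. On this interval, set
$$
(Y,Z)=\big(i^k(c+\beta v),\ i^k\lambda v\big)\ \text{ on }\{N\ge k\},\qquad(Y,Z)=(\xi,0)\ \text{ on }\{N<k\}.
$$
We have $G(Z)=a\lambda$ on $\{N\ge k\}$, so $dY=-ZG(Z)dt+Z\,dW$. By \eqref{match}, the pieces fit together continuously, and $Y=\xi$ from time $t_{N+1}$ on.
So $(Y,Z)$ is a bounded solution. Its initial value $c+r(2-i)p/(1-ip)$ is different for the two values of $p$. By Theorem \ref{main}, the closure of the set of
initial values of solutions contains the segment between these two points.
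\end{proof}

Such terminal conditions are exceptional. The following extends the generic uniqueness theorem of Wang (2026), and uses the same category argument.
Let $\cX$ be the set of $\cF_T$-measurable $\xi$ with $|\xi|\le C$. It is complete in the $L^2$-distance.

\begin{proposition}\label{generic}
Assume $F=0$ and {\rm (B1)--(B2)}. Then \eqref{bsde} has exactly one bounded solution for all $\xi$ in a dense $G_\delta$-subset of $\cX$.
\end{proposition}

\begin{proof}
Bounded solutions with $\xi\in\cX$ exist by Theorem \ref{main}. They satisfy $|Y|\le C$ and a uniform BMO-bound. Let $\mathcal D$ be the set of $\xi\in\cX$ that
admit a bounded solution for which $\int_0^T|Z_t|^2dt$ is a bounded random variable. Since $f(t,y,0)=0$, a stopped solution is again a solution, with a new terminal condition in $\cX$.
Stopping when $\int_0^t|Z_s|^2ds$ reaches a large level shows that $\mathcal D$ is dense.

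Let $\xi\in\mathcal D$, with such a solution $(Y,Z)$, and let $(Y',Z')$ be any bounded solution for $\xi'\in\cX$. Put $H=G(\cdot,Y,Z)$, $H'=G(\cdot,Y',Z')$,
$\Delta Y=Y-Y'$ and $\Delta Z=Z-Z'$. Then
$$
d\Delta Y=-Z(H-H')\,dt+\Delta Z\,(dW-H'dt).
$$
By (B2) and Young's inequality, the drift of $|\Delta Y|^2$ under $\bbQ^{H'}$ is at least $-k|\Delta Y|^2$, where $k=2\rho(C)|Z|(1+|Z|)+\rho(C)^2|Z|^2$.
Since $\int_0^Tk_s\,ds$ is bounded, $\exp(\int_0^tk_s\,ds)|\Delta Y_t|^2$ is a bounded $\bbQ^{H'}$-submartingale. With \eqref{rh} we obtain
$$
\sup_t\|Y_t-Y'_t\|_2\le c'\,\|\xi-\xi'\|_{2q},
$$
where $c'$ and $q$ do not depend on $\xi'$ or $(Y',Z')$. The right side tends to zero as $\xi'\to\xi$ in $\cX$.

Let $O_j$ be the union of all open sets $O\subset\cX$ such that any two bounded solutions with terminal conditions in $O$ satisfy $\sup_t\|Y_t-Y'_t\|_2\le1/j$.
Then $O_j$ is open and contains $\mathcal D$. By Baire's theorem, $\bigcap_jO_j$ is a dense $G_\delta$-set. On it, $Y$ is unique, and hence so is $Z$.
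\end{proof}

\end{document}
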